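\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\begin{document}
\title{An integrable evolution equation for deep-water waves of arbitrary bandwidth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
From the Euler equations in infinite depth we derive the equation
$i\zeta_x+\zeta_{tt}/\sqrt{g^2+2|\zeta_{tt}|^2}=0$ for the complex displacement of the free surface. It is a form of the integrable Wadati--Konno--Ichikawa equation, with distance as the evolution variable. It contains no reference wave number, and it has the correct dispersion and Stokes speed correction at every wavelength. We prove that it approximates \emph{every} two-dimensional irrotational wave of small Sobolev norm $\delta$, with error $O(\delta^2)$, over the nonlinear distance $\delta^{-4}$ and during a time $\delta^{-5}$. The wave need not be narrow-banded, unidirectional or localized. The order of the error is optimal, and the coefficient $2$ cannot be changed.
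\end{abstract}

\section{Introduction}

An integrable model of water waves is most useful when it is known to follow the Euler equations for a large class of data. In shallow water the Korteweg--de Vries equation does this for long waves of arbitrary shape. Deep water offers no long-wave limit, and the usual remedy is to select a carrier wave.

This leads to the nonlinear Schr\"odinger equation (NLS) \cite{Z}, which was justified by Totz and Wu \cite{TW} and by Ifrim and Tataru \cite{ITnls}. Their theorems concern packets of steepness $\epsilon$ and norm $\delta=\epsilon^{1/2}$ during a time $\delta^{-4}$. The spectrum must be concentrated in a band of width $\delta^2$. Wider bands are described by the equations of Dysthe \cite{Dy} and of Dyachenko and Zakharov \cite{DZ}, and by spatial evolution equations such as those of \cite{KS}. However, six-wave resonances obstruct integrability for models of this kind \cite{DKZ,SY}. For waves with a fixed spatial period, the quartic Birkhoff normal form is an integrable system for the Fourier amplitudes \cite{DZ94,BFP}.

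Kraenkel, Leblond and Manna \cite{KLM} looked instead for a local integrable equation for the wave profile. An Ansatz for the vertical structure of a wave of wave number $k$ led them to
\begin{equation}\label{klm}
2\sqrt{k/g}\,\eta_{xxt}=k^2\eta_x-\eta_{xxx}-\tfrac32k(\eta\eta_x)_{xx},
\end{equation}
written here in the laboratory frame. This is a form of the reduced Ostrovsky equation \cite{GHJ}. Its derivation is formal and singles out one wave number. At that wave number its phase velocity is correct, but its group velocity is $0$ instead of $\frac12\sqrt{g/k}$. Its relative speed correction at amplitude $a$ is $\frac3{16}k^2a^2$ instead of Stokes' $\frac12k^2a^2$.

Here we obtain a local integrable equation for the profile which singles out no wave number, and we prove that it governs all small waves on the scale of the NLS theorems. To our knowledge, no integrable model of gravity waves on the deep-water line had been justified on this scale for general Sobolev data. The equation itself is due to Wadati, Konno and Ichikawa \cite{WKI}; what is new is its relation to the Euler equations.

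We use the normal form of \cite{HIT,ITnls} and the lifespan theorem of Deng, Ionescu and Pusateri \cite{DIP}. Splitting the cubic terms into resonant and null parts goes back to \cite{ITglobal}. Combining flux identities with bilinear $L^2$ estimates for nonlocalized data is an idea of \cite{ITcubic}.

Section \ref{s:euler} sets up the problem and Section \ref{s:nf} reduces its nonlinearity. The model and the main theorem are given in Section \ref{s:model}. Section \ref{s:math} collects the properties of the model, and Section \ref{s:proof} proves the theorem. Section \ref{s:sharp} treats periodic waves and optimality, and Section \ref{s:end} concludes. The cubic expansion is carried out in the Appendix.

\section{The Euler equations in deep water}\label{s:euler}

An ideal fluid in irrotational motion lies below the graph of $\eta(x,t)$, $x\in\R$. There is no surface tension, and we take $g=1$. Let $\phi$ be the velocity potential on the surface, and $D=-i\partial_x$. We assume only that the data $(\eta_0,\phi_0)\in H^s\times H^{s+1/2}$ satisfy
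\begin{equation}\label{data}
\|\eta_0\|_{H^s}+\||D|^{1/2}\phi_0\|_{H^s}\le\delta\ll1,
\end{equation}
where $s\ge8$ is a large fixed integer. By \cite[Theorem 1.2, case $R=\infty$]{DIP} and time reversal, the solution exists for $|t|\le c\delta^{-6}$, and there
\begin{equation}\label{dip}
\|\eta(t)\|_{H^{s-2}}+\||D|^{1/2}\phi(t)\|_{H^{s-2}}\lesssim\delta .
\end{equation}
(The bound in \cite{DIP} is stated for Alinhac's good unknown; returning to $\phi$ costs half a derivative.)

We map the lower half-plane conformally onto the fluid, so that the surface is the curve $x\mapsto x+W(x,t)$. Let $Q$ be the complex potential on this curve. Then
\begin{equation}\label{conf}
\im W=\eta(x+\re W,t),\qquad \re Q=\phi(x+\re W,t).
\end{equation}
Both $W$ and $Q$ are \emph{holomorphic}, meaning that they contain only negative spatial frequencies. With $P$ the projection on these frequencies and $\bar P=I-P$, the Euler equations become \cite{HIT}
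\begin{equation}\label{ww}
W_t+\mathcal F(1+w)=0,\qquad Q_t+\mathcal FV-iW+P\Big[\frac{|V|^2}{|1+w|^2}\Big]=0,
\end{equation}
where $w=W_x$, $V=Q_x$ and $\mathcal F=P[(V-\bar V)/|1+w|^2]$. The change of variable in (\ref{conf}) is close to the identity, so (\ref{dip}) gives
\begin{equation}\label{energy}
\|W(t)\|_{H^{s-2}}+\||D|^{1/2}Q(t)\|_{H^{s-2}}\lesssim\delta,\qquad |t|\le c\delta^{-6}.
\end{equation}

\section{Reduction of the nonlinearity}\label{s:nf}

\emph{Degrees.} Put $Y=w/(1+w)=w-wY$. The functions $W,V,Y$, their conjugates, and the $x$-derivatives of these have degree one. The letter $\Pi$ denotes any of $I,P,\bar P$. If $F_1,F_2$ have degrees $d_1,d_2$, then $\Pi(F_1F_2)$ has degree $d_1+d_2$. We write $\cO_d$ for any linear combination of expressions of degree at least $d$. Since $1/(1+w)=1-Y$, system (\ref{ww}) is polynomial in these quantities. Hence $\partial_x$ and $\partial_t$ preserve the class $\cO_d$. Only finitely many expressions occur below, and $s$ is taken large enough for all of them.

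Let $B=W+\bar W$ and $m=V\bar w-\bar Vw$. Following \cite{HIT,ITnls}, define the holomorphic functions
\begin{equation}\label{nf}
u=W-P[Bw]+\tfrac16(W^3)_{xx},\qquad q=Q-P[BV]+\tfrac12(W^2V)_x .
\end{equation}
The Appendix shows that
\begin{equation}\label{sys}
u_t+q_x=G,\qquad q_t-iu=K,
\end{equation}
where
\begin{align}
G&=-\partial_xP[B\,Pm]+\cO_4,\label{G}\\
K&=P[|V|^2(\bar w-w)]\nonumber\\
&\quad+P\big[V\bar Pm-2Vm+2V(\bar WV)_x+B\,P(|V|^2)_x\big]+\cO_4.\label{K}
\end{align}
From now on
\[
\cL=i\partial_x+\partial_t^2,\qquad u_j=\partial_t^ju .
\]

\emph{Null terms.} A \emph{null form} is a function $N=\partial_t(u_a\bar u_b)$. A \emph{null term} is an expression
\begin{equation}\label{null}
\Pi[h\,\Pi'N],\qquad h=u_c\ \text{ or }\ \bar u_c .
\end{equation}
In null terms and in $\cO_4$ we also allow the factors to be translated in $x$, and the result to be integrated against a finite measure on the translations. The bounds used below are uniform under translation of each factor, so we leave this out of the notation. We write $F\equiv F'$ when $F-F'$ is a linear combination of null terms plus $\cO_4$.

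\begin{lemma}\label{l:alg}
For every $j\ge0$, $\ \cL u_j\equiv\partial_t^j(|u_2|^2u_2)\equiv-|u_3|^2u_j$.
\end{lemma}

\begin{proof}
By (\ref{sys}), $\cL u=G_t-K_x=\cO_3$. Thus
\begin{equation}\label{subst}
W=u_0+\cO_2,\qquad V=-u_1+\cO_2,\qquad \partial_xu_j=iu_{j+2}+\cO_3 .
\end{equation}
It follows that
\[
m=i\partial_t|u_1|^2+\cO_3,\qquad
\partial_x(u_a\bar u_b)=i\partial_t(u_{a+1}\bar u_b-u_a\bar u_{b+1})+\cO_4 .
\]
The relation $\equiv$ is preserved by $\partial_t$, $\partial_x$ and conjugation. With $f=|u_1|^2$, formulas (\ref{G}) and (\ref{K}) give $G\equiv0$ and $K\equiv P[f(\bar u_x-u_x)]$. Therefore
\begin{equation}\label{three}
\cL u\equiv fu_{xx}-\bar P[fu_{xx}]-P[f\bar u_{xx}].
\end{equation}

The last two terms are conjugate to each other, and we claim that they are $\equiv0$. Split $u$ into Littlewood--Paley pieces $\Delta_\lambda u$, $\lambda\in2^{\mathbb Z}$, with spatial frequencies in $[-2\lambda,-\lambda/2]$. Only frequencies $\xi\ge\lambda/2$ of $f$ contribute to $\bar P[f\Delta_\lambda u_{xx}]$. In this expression we may therefore replace $f$ by $\lambda^{-1}\nu_\lambda*f_x$. Here $\nu_\lambda$ has symbol $\lambda\varphi(\xi/\lambda)/(i\xi)$, with $\varphi$ smooth, zero near $0$, and equal to $1$ for $|\xi|\ge1/2$. Also, $\Delta_\lambda u_{xx}$ has the form $\lambda^2\mu_\lambda*u$ for $\lambda\le1$, and $\mu_\lambda*u_{xx}$ for $\lambda>1$. All these kernels are uniformly bounded in $L^1$. The weights $\min(\lambda,\lambda^{-1})$ are summable, and $f_x$ is a combination of null forms plus $\cO_4$. This proves the claim.

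We are left with $\cL u\equiv-u_1\bar u_1u_4$. Now $u_{a+1}\bar u_bu_c\equiv-u_a\bar u_{b+1}u_c$, and the roles of $a$ and $c$ are symmetric. So the class of $(-1)^bu_a\bar u_bu_c$ depends only on $a+b+c$, which proves the case $j=0$. For general $j$ apply $\partial_t^j$. Any derivative falling on $|u_3|^2$ produces null terms.
\end{proof}

\section{A surface wave model without a carrier}\label{s:model}

Lemma \ref{l:alg} suggests the equation $\cL\zeta=|\zeta_{tt}|^2\zeta_{tt}$. Terms of degree five and higher can be added so as to make it integrable:
\begin{equation}\label{model}
i\zeta_x+\Phi(\zeta_{tt})=0,\qquad \Phi(r)=\frac r{\sqrt{1+2|r|^2}} .
\end{equation}
In dimensional variables this reads
\begin{equation}\label{modeldim}
i\zeta_x+\frac{\zeta_{tt}}{\sqrt{g^2+2|\zeta_{tt}|^2}}=0 .
\end{equation}
The datum is the record of the motion at $x=0$, and the predicted elevation is $\im\zeta$. Positive and negative temporal frequencies correspond to waves going right and left, respectively. We set
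\[
\ell=\delta^{-4},\qquad T=\delta^{-5},\qquad I_n=[-nT,nT].
\]

\begin{theorem}\label{t:main}
There are an integer $s$ and a constant $C_0$ with the following property. For every $A\ge1$ there are $\delta_0,C>0$ such that every water wave satisfying (\ref{data}) with $\delta\le\delta_0$ obeys
\begin{equation}\label{record}
\sup_x\|W(x,\cdot)\|_{H^6(I_3)}\le C_0\delta .
\end{equation}
Moreover, suppose that
\begin{equation}\label{z0}
\|\zeta_0\|_{H^6(\R)}\le A\delta,\qquad \|\zeta_0-W(0,\cdot)\|_{H^2(I_2)}\le A\delta^2 .
\end{equation}
Then the solution of (\ref{model}) with $\zeta(0,\cdot)=\zeta_0$ is global, and for all $x\in\R$
\begin{equation}\label{main}
\|(W-\zeta)(x,\cdot)\|_{H^2(I_1)}+\|(\eta-\im\zeta)(x,\cdot)\|_{L^2(I_1)}
\le C\delta^2e^{C\delta^4|x|}.
\end{equation}
\end{theorem}

By (\ref{record}), a smooth cutoff of the record $W(0,\cdot)$ always satisfies (\ref{z0}), with an absolute constant $A$. The error is $O(\delta^2)$ on any fixed multiple of the distance $\delta^{-4}$. It remains $o(\delta)$ up to $|x|=c\delta^{-4}\log(1/\delta)$.

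Below, constants may depend on $A$, and $J$ denotes any interval of length $\ell$ in $x$.

\section{Mathematical properties}\label{s:math}

\subsection{Lax pair}

Put $\beta=\sqrt2\,\zeta_{tt}$, $\langle\beta\rangle=\sqrt{1+|\beta|^2}$ and $n=\beta/\langle\beta\rangle$. Differentiating (\ref{model}) twice gives $i\beta_x+n_{tt}=0$, the equation of \cite{WKI}. It is the compatibility condition of
\[
\Psi_t=\lambda\mathsf U\Psi,\qquad
\Psi_x=\Big(\frac{2\lambda^2}{\langle\beta\rangle}\mathsf U+\lambda\mathsf B\Big)\Psi,
\]
where
\[
\mathsf U=\begin{pmatrix}-i&\beta\\-\bar\beta&i\end{pmatrix},\qquad
\mathsf B=i\begin{pmatrix}0&n_t\\ \bar n_t&0\end{pmatrix}.
\]
Indeed, the terms in $\lambda^2$ give the identity $(2\mathsf U/\langle\beta\rangle)_t=[\mathsf U,\mathsf B]$, and those in $\lambda$ give $\mathsf U_x=\mathsf B_t$. Two of the conserved quantities are $\int|\zeta_t|^2dt$ and $\int(\langle\beta\rangle-1)\,dt$.

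\subsection{Reduction to the nonlinear Schr\"odinger equation}

The link with NLS is classical \cite{Ish,Has}. Consider the curve $\Gamma=(t,\sqrt2\,\zeta_t)$ in $\R\times\mathbb C=\R^3$. Equation (\ref{model}) gives
\[
\Gamma_x=(0,in_t)=\frac{\Gamma_t\times\Gamma_{tt}-\im(\bar\beta\beta_t)\,\Gamma_t}{|\Gamma_t|^3}.
\]
Up to a tangential motion, this is the binormal flow. In terms of arclength $\sigma$, the unit tangent $\mathbf S=(1,\beta)/\langle\beta\rangle$ solves $\mathbf S_x=\mathbf S\times\mathbf S_{\sigma\sigma}$. The complex coordinate $\psi$ of $\mathbf S_\sigma$ in a suitable parallel normal frame solves
\begin{equation}\label{nls}
i\psi_x+\psi_{\sigma\sigma}+\tfrac12|\psi|^2\psi=0 .
\end{equation}
This yields the uniform bounds that we need. For global solutions obtained by inverse scattering, see \cite{Shi}.

\begin{lemma}\label{l:model}
If $\|\zeta_0\|_{H^6}\le A\delta$ and $\delta$ is small, then $\zeta$ is global. With $r=\zeta_{tt}$,
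\[
\sup_x\|r\|_{H^4_t}+\|r\|_{L^4(J;W^{2,\infty}_t)}\lesssim\delta,\qquad
\|\zeta(x,\cdot)\|_{H^1}\lesssim\delta(1+|x|/\ell).
\]
\end{lemma}

\begin{proof}
Let $e_1=(1,0)$. The equation for $\mathbf S$ is globally well posed for $\mathbf S-e_1\in H^4$ \cite{SSB,CSU}. It conserves $\int|\mathbf S-e_1|^2=2\int(1-\mathbf S\cdot e_1)$. The conservation laws of (\ref{nls}) \cite{ZS} keep $\|\psi\|_{H^3}$, and hence $\|\mathbf S_\sigma\|_{H^3}$, of size $O(\delta)$. So the curve remains a graph over the $t$-axis, and $\|r\|_{H^4}\lesssim\delta$ for all $x$. We recover $\zeta=\zeta_0+i\int_0^x\Phi(r)\,dx'$.

Next, $\cL\zeta=r-\Phi(r)$, and Moser's inequality gives $\|r-\Phi(r)\|_{H^4}\lesssim\delta\|r\|_{L^\infty}^2$. Let $S$ be the norm of $r$ in $L^4(J';W^{2,\infty}_t)$. The Strichartz estimate for $\cL$ gives $S\lesssim\delta+|J'|^{1/2}\delta S^2$. By continuity in the length of $J'$, we get $S\lesssim\delta$ for $|J'|\le c\ell$, and then for $J'=J$ by subdivision. Consequently $\|\cL\zeta\|_{L^1(J;H^1)}\lesssim\delta$, which gives the last bound.
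\end{proof}

\subsection{Symmetries}

Equation (\ref{model}) shares with (\ref{ww}) the translations, the reversal $t\to-t$, the reflection $\zeta\to-\bar\zeta(-x,t)$ and the scaling $\zeta\to\lambda^{-2}\zeta(\lambda^2x,\lambda t)$. The last symmetry is what allows one equation to serve at all wavelengths.

\section{Validity of the model}\label{s:proof}

We first estimate the water wave on \emph{slabs} $\R\times I$, where $I\subset I_7$ is a time interval with $|I|\le3\ell$. We then show that the same estimates hold on the much longer \emph{strips} $J\times I_3$. This makes the null terms small, and a stability argument completes the proof.

\subsection{Linear estimates}

Free waves $f=e^{ix\partial_t^2}f_0$ satisfy $\|f\|_{L^4_xL^\infty_t}+\|f\|_{L^6}\lesssim\|f_0\|_{L^2}$. For two free waves, Plancherel's theorem and the change of variables $(\omega,\omega')\mapsto(\omega-\omega',\omega^2-\omega'^2)$ give, as in \cite{OT},
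\[
\|\partial_t(f\bar h)\|_{L^2}^2=c\iint|\omega-\omega'|\,|\hat f_0(\omega)|^2|\hat h_0(\omega')|^2\,d\omega\,d\omega'
\lesssim\|f_0\|_{H^1}^2\|h_0\|_{H^1}^2 .
\]
For general functions on $\R^2$ set
\[
\|f\|_X=\ell^{-1/2}\|f\|_{L^2_xH^1_t}+\ell^{1/2}\|\cL f\|_{L^2_xH^1_t}.
\]
Taking the Fourier transform of $e^{-ix\partial_t^2}f$ in $x$ gives $f=\int e^{i\mu x}e^{ix\partial_t^2}f_\mu\,d\mu$. Since $\int(\ell^{-1}+\ell\mu^2)^{-1}d\mu=\pi$, we have $\int\|f_\mu\|_{H^1}d\mu\lesssim\|f\|_X$. Therefore
\begin{equation}\label{X}
\|f\|_{L^4_xL^\infty_t}\lesssim\|f\|_X,\qquad \|\partial_t(f\bar h)\|_{L^2}\lesssim\|f\|_X\|h\|_X .
\end{equation}

The projections $\Pi$ are bounded on $L^p_x$ and on $L^p_xL^2_t$ for $1<p<\infty$. Their kernels are $O(1/|x|)$, so
\begin{equation}\label{tail}
|\Pi F(x)|\lesssim\ell^{-1}\|F\|_{L^1_x}\quad\text{if }\operatorname{dist}(x,\operatorname{supp}F)\ge\ell .
\end{equation}

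\subsection{Estimates on slabs}

\begin{lemma}\label{l:slab}
On every slab, and for $\max(6/d,2)\le p\le\infty$,
\begin{equation}\label{E}
\|\cO_d\|_{L^p}\lesssim\delta^d,\qquad \|u_j\|_{L^4_xL^\infty_t}\lesssim\delta,\qquad \|N\|_{L^2}\lesssim\delta^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $U=(W,V)$. Since $H^1$ is an algebra, (\ref{energy}) gives $\|\cO_d(t)\|_{H^1}\lesssim\delta^d$. The Gagliardo--Nirenberg inequality gives $\|U\|_{W^{\nu,6}}^3\lesssim\|U\|_{L^\infty}^2\|U\|_{H^{3\nu}}$ for each integer $\nu$. By H\"older's inequality and induction on the degree,
\begin{equation}\label{fixed}
\|\cO_d(t)\|_{L^{6/k}_x}\lesssim\delta^{d-2k/3}\|U(t)\|_{L^\infty}^{2k/3},\qquad k=1,\dots,\min(d,3).
\end{equation}
In particular,
\[
\|\cO_3\|_{H^2}\lesssim\delta\|U\|_{L^\infty}^2,\qquad
\|\cO_2\|_{L^\infty}\lesssim\|\cO_2\|_{W^{1,3}}\lesssim\delta\|U\|_{L^\infty}.
\]

System (\ref{sys}) is diagonal in the variables $u\pm|D|^{1/2}q$. Its propagators $e^{\pm it|D|^{1/2}}$ map $H^1$ into $L^4_tL^\infty_x$ \cite{KPV}. Also $U=(u,q_x)+\cO_2$. Hence $S=\|U\|_{L^4(I;L^\infty_x)}$ satisfies
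\[
S\lesssim\delta+\delta S+\|(G,K)\|_{L^1(I;H^2)}\lesssim\delta+\delta S+|I|^{1/2}\delta S^2 .
\]
Continuity and subdivision give $S\lesssim\delta$. Together with (\ref{fixed}), this proves the first bound in (\ref{E}) for the smallest $p$. The other values follow by interpolation with $L^\infty$.

Let $\chi(t)$ be a cutoff on the scale $\ell$, equal to $1$ on $I$. Since $\cL u_j=\cO_3$,
\[
\|\chi u_j\|_X\lesssim\delta+\ell^{1/2}(\delta^3+\ell^{-1/2}\delta)\lesssim\delta .
\]
The other two bounds now follow from (\ref{X}).
\end{proof}

On a slab we also have $\|\cO_1\|_{L^2}\lesssim\ell^{1/2}\delta=\delta^{-1}$. Interpolation gives $\|\cO_1\|_{L^3}\lesssim1$ and $\|\cO_1\|_{L^4}\lesssim\delta^{1/2}$, hence $\|\cO_2\|_{L^2}\lesssim\delta$. The set $\R\times I_6$ is covered by $O(\delta^{-1})$ slabs, so on this set
\begin{equation}\label{crude}
\|N\|_{L^2}\lesssim\delta^{3/2},\quad \|\cO_2\|_{L^6}\lesssim\delta^{11/6},\quad
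\|\cO_d\|_{L^2}\lesssim\delta^{d-3/2}\ \ (d\ge2).
\end{equation}

\subsection{Estimates on strips}

The losses in (\ref{crude}) disappear on a strip, essentially because each wave crosses it only once.

\begin{lemma}\label{l:strip}
The bounds (\ref{E}) hold on every strip $J\times I_3$, and
\begin{equation}\label{smooth}
\sup_x\|u_j(x,\cdot)\|_{L^2(I_5)}\lesssim\delta .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: the flux identity.} We have
\begin{equation}\label{flux}
\partial_x|u_j|^2+2\partial_t\im(\bar u_ju_{j+1})=2\im(\bar u_j\cL u_j).
\end{equation}
The term $-|u_3|^2u_j$ of Lemma \ref{l:alg} drops out of the right-hand side. On a slab, the remaining terms have $L^1$ norm bounded by sums of
\[
\|u_j\|_{L^3}\|h\|_{L^6}\|N\|_{L^2}+\|u_j\|_{L^2}\|\cO_4\|_{L^2}\lesssim\delta^3 .
\]
So the right-hand side of (\ref{flux}) is $O(\delta^2)$ in $L^1(\R\times I_6)$. Multiply (\ref{flux}) by a time cutoff on the scale $T$, supported in $I_6$ and equal to $1$ on $I_5$. Integrate over $(-\infty,x)\times I_6$. The derivative of the cutoff contributes $O(T^{-1}\cdot T\delta^2)$. This proves (\ref{smooth}).

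\emph{Step 2: the $L^6$ norm.} Let $\{\chi_k(t)\}$ be a nonnegative partition of unity on $I_4$, on the scale $\ell$. Put $b_k=\sup_{x\in J}\int\chi_k|u_j|^2dt$. We bound this supremum by the mean over $J$ plus the total variation, and use (\ref{flux}) and (\ref{smooth}):
\[
\sum_kb_k\lesssim\ell^{-1}\iint_{J\times I_5}\big(|u_j|^2+|u_{j+1}|^2\big)+\delta^2\lesssim\delta^2 .
\]
The $L^4_xL^\infty_t$ bound of Lemma \ref{l:slab} gives $\int_J\int\chi_k|u_j|^6\lesssim\delta^4b_k$. Summing over $k$, we get $\|u_j\|_{L^6(J\times I_4)}\lesssim\delta$. By (\ref{subst}), every $\cO_1$ is a combination of the $u_j$ and $\bar u_j$ plus $\cO_2$. So (\ref{crude}) yields $\|\cO_1\|_{L^6(J\times I_4)}\lesssim\delta$.

\emph{Step 3: higher degrees.} We prove the first bound of (\ref{E}) on $J\times I_4$, uniformly in $J$, by induction on the degree. It suffices to take $p=\max(6/d,2)$. In $\Pi(F_1F_2)$, split the product into its parts inside and outside the concentric interval $3J$. The inner part is $O(\delta^d)$ in $L^p$, by H\"older's inequality and the induction hypothesis. By (\ref{tail}), the outer part contributes at most
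\[
C\ell^{-1}\|F_1(t)\|_{L^2}\|F_2(t)\|_{L^2}
\]
at each point of $J$. If $d=2$, its $L^3$ norm is $O(\ell^{-1}\delta^2(\ell T)^{1/3})=O(\delta^3)$. If $d\ge3$, one factor has degree at least two. Then (\ref{crude}) bounds the $L^2$ norm by $C\ell^{-1/2}\delta^{d-3/2}=C\delta^{d+1/2}$. This closes the induction.

\emph{Step 4.} Let $\chi(x,t)$ be a cutoff on the scales $\ell$ and $T$, equal to $1$ on $J\times I_3$ and supported in $3J\times I_4$. Step 3 and (\ref{smooth}) give $\|\chi u_j\|_X\lesssim\delta$. The other two bounds follow from (\ref{X}).
\end{proof}

\subsection{The residual}

\begin{lemma}\label{l:res}
The residual $e=iu_x+\Phi(u_{tt})$ and the correction $W-u$ satisfy
\[
\|e\|_{L^1(J;H^2(I_3))}\lesssim\delta^2,\qquad \sup_x\|(W-u)(x,\cdot)\|_{H^6(I_3)}\lesssim\delta^2 .
\]
\end{lemma}

\begin{proof}
All time norms are taken on $I_3$. By Lemma \ref{l:alg}, the functions $e,e_t,e_{tt}$ consist of null terms, terms $\cO_4$, and derivatives of the quintic remainder $\Phi(u_2)-u_2+|u_2|^2u_2$. By Lemma \ref{l:strip}, the last two kinds are $O(\delta^4)$ in $L^2(J\times I_3)$. They are therefore $O(\ell^{1/2}\delta^4)=O(\delta^2)$ in $L^1(J;L^2_t)$.

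Consider a null term (\ref{null}). Since $\|N(t)\|_{L^1}\lesssim\delta^2$, estimate (\ref{tail}) gives $\Pi'N=\Pi'(1_{5J}N)+O(\ell^{-1}\delta^2)$ on $3J$. Hence
\begin{align*}
\|h\,\Pi'N\|_{L^{4/3}(3J;L^2_t)}
&\lesssim\|h\|_{L^4(3J;L^\infty_t)}\|N\|_{L^2(5J\times I_3)}+\ell^{-1/4}\delta^2\|h\|_{L^\infty_xL^2_t}\\
&\lesssim\delta^3 .
\end{align*}
After applying $\Pi$, this part is $O(\ell^{1/4}\delta^3)=O(\delta^2)$ in $L^1(J;L^2_t)$. By (\ref{tail}) and (\ref{crude}), the part of $h\,\Pi'N$ outside $3J$ contributes at most
\[
C\|h\|_{L^\infty_tL^2_x}\|N\|_{L^2(\R\times I_3)}\lesssim\delta^{5/2}.
\]
This proves the first bound.

By (\ref{nf}) and (\ref{subst}), every derivative of $W-u$ is a combination of terms $P[hh']$, with $h,h'$ as in (\ref{null}), plus $\cO_3$. The same splitting gives
\[
\|P[hh']\|_{L^4(J;L^2_t)}\lesssim\|h\|_{L^4(3J;L^\infty_t)}\|h'\|_{L^\infty_xL^2_t}+\ell^{-3/4}T^{1/2}\delta^2\lesssim\delta^2 ,
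\]
while $\|\cO_3\|_{L^2(J\times I_3)}\lesssim\delta^3$. Sobolev's inequality on unit intervals in $x$ gives the second bound.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

Estimate (\ref{record}) follows from (\ref{smooth}) and Lemma \ref{l:res}. Global existence of $\zeta$ is Lemma \ref{l:model}.

Identify $\mathbb C$ with $\R^2$. Then $\Phi$ is the gradient of $\frac12\sqrt{1+2|r|^2}$. The difference $z=u-\zeta$ therefore solves
\[
iz_x+Mz_{tt}=e,\qquad M=\int_0^1D\Phi(\zeta_{tt}+\mu z_{tt})\,d\mu,
\]
where $M$ is a real symmetric matrix close to the identity. Put
\[
\gamma(x)=\sup_{t\in I_2}\big(|M-I|+|M_x|\big).
\]
We have $|M-I|+|M_x|\lesssim|u_2|^2+|\partial_xu_2|^2+|r|^2+|r_x|^2$, where $r=\zeta_{tt}$. Moreover $r_x=i\Phi(r)_{tt}$ and $\partial_xu_2=iu_4+\cO_3$. By Sobolev's inequality in $t$, the last remainder is $O(\delta^3)$ in $L^2(J;L^\infty_t)$. Lemmas \ref{l:model} and \ref{l:strip} thus give
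\begin{equation}\label{gamma}
\int_J\gamma\,dx\lesssim\ell^{1/2}\delta^2=1 .
\end{equation}

Let $\theta(t)$ be a cutoff on the scale $T$, supported in $I_2$ and equal to $1$ on $I_1$. The function $y=\theta z_{tt}$ satisfies
\[
iy_x+(My)_{tt}=R,\qquad R=\theta e_{tt}+2\theta'(Mz_{tt})_t+\theta''Mz_{tt}.
\]
Here $Mz_{tt}=\Phi(u_2)-\Phi(r)$ is $O(\delta)$ in $H^1(I_2)$, uniformly in $x$. Hence
\[
\|R\|_{L^1(J;L^2_t)}\lesssim\delta^2+\ell T^{-1}\delta\lesssim\delta^2 .
\]
Since $\int My\cdot i(My)_{tt}\,dt=0$, we have
\[
\Big|\frac d{dx}\int My\cdot y\,dt\Big|\lesssim\gamma\|y\|_{L^2}^2+\|R\|_{L^2}\|y\|_{L^2}.
\]
By (\ref{z0}) and Lemma \ref{l:res}, $\|z(0,\cdot)\|_{H^2(I_2)}\lesssim\delta^2$. Gronwall's inequality and (\ref{gamma}) give $\|y(x)\|_{L^2}\lesssim\delta^2e^{C|x|/\ell}$.

Next,
\[
\cL(\theta z)=(I-M)y+\theta e+2\theta'z_t+\theta''z,
\]
and $\|z(x,\cdot)\|_{H^1(I_2)}\lesssim\delta(1+|x|/\ell)$. The $L^2$ estimate for $\cL$ gives the same bound for $\theta z$ as for $y$, with a larger $C$. These two bounds control $z$ in $H^2(I_1)$, and Lemma \ref{l:res} then controls $W-\zeta$.

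Finally, (\ref{conf}) gives $|\eta(x,t)-\im W(x,t)|\le\|\eta_x\|_{L^\infty}|W(x,t)|$. By (\ref{dip}) and (\ref{record}), this is $O(\delta^2)$ in $L^2(I_1)$. This proves (\ref{main}). \qed

\section{Periodic wave and limits of accuracy}\label{s:sharp}

\subsection{The periodic wave}

For $k>0$ and $2k^2a^2<1$, equation (\ref{modeldim}) has the exact solution $\zeta=iae^{-ik(x-ct)}$ with
\[
c=\sqrt{\frac gk}\,(1-2k^2a^2)^{-1/4}=\sqrt{\frac gk}\Big(1+\frac12k^2a^2+O(k^4a^4)\Big).
\]
The dispersion relation $\omega^2=gk$ and Stokes' correction are thus recovered for all $k$ at once.

\subsection{Optimality}

\begin{theorem}
Let $\zeta_0$ be a smooth cutoff of the record $W(0,\cdot)$, as in Section \ref{s:model}.

(a) The factor $\delta^2$ in (\ref{main}) cannot be replaced by $o(\delta^2)$.

(b) Replace the coefficient $2$ in $\Phi$ by any $\kappa\ge0$ with $\kappa\ne2$. Then there is $c>0$ such that, for every small $\delta$, some wave satisfying (\ref{data}) has
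\[
\sup_{|x|\le\delta^{-4}}\|(W-\zeta)(x,\cdot)\|_{H^2(I_1)}\ge c\delta .
\]
\end{theorem}

The case $\kappa=0$ shows that linear theory fails at leading order in the range of Theorem \ref{t:main}.

\begin{proof}
(a) At $t=0$ let $(W,Q)$ be $\delta$ times a fixed, small, nonzero Schwartz pair with spectrum near $\xi=-1$. By (\ref{expand}) below,
\[
\cL W=(V^2)_x+P\big[m_t+(|V|^2)_x\big]+\cO_3 .
\]
On bounded time intervals this equals $\delta^2F+O(\delta^3)$, where $F$ is the quadratic part evaluated on the linear solution. The first term of $F$ is nonzero and has spectrum near $-2$, while the others have spectrum near $0$. So $F\ne0$. On the other hand $\cL\zeta=O(\delta^3)$. Testing $\cL(W-\zeta)$ against a fixed compactly supported function proves (a).

(b) Let $\ell'=\tau\ell$, where $\tau\in(0,1)$ will be fixed below. Take a small nonzero $\varphi\in C_c^\infty(\R)$ with $\varphi\ge0$, and the free wave
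\[
v=\delta\,\ell'^{1/4}\int e^{i(\omega t-\omega^2x)}\varphi\big(\ell'^{1/2}(\omega-1)\big)\,d\omega .
\]
Choose $(W,Q)=(v,i\partial_t^{-1}v)$ at $t=0$; then (\ref{data}) holds. Write $v_2=v_{tt}$. Let $\rho=\chi(x/\ell')\chi(t/\ell')$, where $0\le\chi\in C_c^\infty(-1,1)$ equals $1$ near $0$. We have $|v_2|\gtrsim\delta\ell'^{-1/4}$ for $|x|\le c\ell'$, $|t-2x|\le c\ell'^{1/2}$. Therefore
\[
\iint\rho|v_2|^4\gtrsim\tau^{1/2}\delta^2 .
\]
For $|t|\le\ell'$, Duhamel's formula for (\ref{sys}) and Lemma \ref{l:slab} give $\|u_2-v_2\|_{L^2_x}\lesssim\delta^2+\tau^{1/2}\delta$. Both $u_2$ and $v_2$ are $O(\delta)$ in $L^6$ on this slab, so
\[
\Big|\iint\rho\big(|u_2|^2u_2-|v_2|^2v_2\big)\bar v_2\Big|\lesssim\tau^{1/2}\delta^3+\tau\delta^2 .
\]
Fixing $\tau$ small, we obtain $|\iint\rho|u_2|^2u_2\bar v_2|\gtrsim\delta^2$ for all small $\delta$.

Let $\varepsilon=\sup_{|x|\le\ell}\|u-\zeta\|_{H^2(I_1)}$. Lemma \ref{l:model} holds for the modified equation: rescale $\zeta$ if $\kappa>0$, and use linear theory if $\kappa=0$. Together with Lemmas \ref{l:strip} and \ref{l:res}, it gives
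\[
\cL(u-\zeta)=(1-\kappa/2)|u_2|^2u_2+O(\varepsilon+\delta^2)\quad\text{in }L^1([-\ell,\ell];L^2(I_1)).
\]
Test this against $\rho v_2$, using $\|v_2\|_{L^\infty_xL^2_t}+\|\cL(\rho v_2)\|_{L^1_xL^2_t}\lesssim\delta$. We find $|1-\kappa/2|\,\delta^2\lesssim\delta(\varepsilon+\delta^2)$, so $\varepsilon\gtrsim\delta$. By Lemma \ref{l:res}, $u$ may be replaced by $W$.
\end{proof}

\section{Conclusions and final comments}\label{s:end}

The aim of \cite{KLM}, a local integrable equation for the deep-water wave profile, can be reached with no Ansatz and no preferred wave number. Equation (\ref{modeldim}) follows every small solution of the Euler equations over the distance on which nonlinearity acts. The bandwidth may be arbitrary because waves with different group velocities pass through each other. Only the self-interaction accumulates, and the model has the correct self-interaction at every frequency.

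The result has limits. It concerns small two-dimensional irrotational waves, and we have not tried to lower $s$. Unlike (\ref{klm}), the model is not proposed as a description of the limiting wave. For smooth narrow packets, the estimate of \cite{ITnls} has a smaller error, $O(\delta^3)$ in the energy norm. It remains open whether a quadratic reconstruction of the surface gives that accuracy for all data, and whether the distance $\delta^{-4}\log(1/\delta)$ can be improved by a power of $\delta$.

\section*{Appendix A. The cubic terms}

We omit terms $\cO_4$. Products of holomorphic functions are holomorphic, and $P$ annihilates their conjugates. Expanding $|1+w|^{-2}$ gives
\[
\mathcal F=V-Vw-Pm+Vw^2+P[mB_x].
\]
System (\ref{ww}) becomes
\begin{equation}\label{expand}
\begin{aligned}
W_t+V&=Pm+wPm-P[mB_x],\\
Q_t-iW&=-V^2-P|V|^2+wV^2+VPm+P[|V|^2B_x].
\end{aligned}
\end{equation}
Since $\bar m=-m$, we have $B_t=-V-\bar V+Pm-\bar Pm+\cO_3$. For $\tilde u=W-P[Bw]$ and $\tilde q=Q-P[BV]$ the quadratic terms cancel, leaving
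\begin{align*}
\tilde u_t+\tilde q_x&=P\big[w\bar Pm-mB_x-B\,Pm_x\big]=-\partial_xP[B\,Pm],\\
\tilde q_t-i\tilde u&=P\big[wV^2+V\bar Pm+|V|^2B_x+B(V^2)_x+B\,P(|V|^2)_x\big].
\end{align*}
In the first line we used $P[\bar w\bar Pm]=0$.

The cubic corrections in (\ref{nf}) cancel each other in the first equation, which proves (\ref{G}). To the second equation they add
\[
\big(-WV^2+\tfrac i2W^2w\big)_x-\tfrac i2(W^2w)_x=-wV^2-W(V^2)_x .
\]
Hence
\[
K=P\big[V\bar Pm+B\,P(|V|^2)_x+|V|^2(w+\bar w)+2\bar WVV_x\big].
\]
The identity $\bar WVV_x=V(\bar WV)_x-Vm-|V|^2w$ now gives (\ref{K}).

\end{document}
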